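\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\x}{\times}
\newcommand{\sC}{\mathsf{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Calder\'on problem with form-bounded potentials]{Calder\'on Problem with Partial Data and Form-bounded Potentials on Unknown Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cauchy data of $\Delta_g+V$ on an arbitrary non-empty open subset of the boundary of a compact Riemann surface determine the surface, up to conformal equivalence, together with the potential. The potential may be any complex measure whose total variation is infinitesimally form-bounded. This covers $L^p$ for every $p>1$, the endpoint space $L\log L$, and Kato class measures. We deduce two results on inverse scattering.
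\end{abstract}

\maketitle

\section{Introduction}

In the inverse problem that originates with Calder\'on \cite{Ca}, one observes solutions of a Schr\"odinger equation at the boundary of a manifold $M$ and tries to deduce the potential $V$, and if possible the geometry. When only an open set $\Gamma\subset\pl M$ is accessible, the observations form the Cauchy data space
\begin{equation}\label{cauchy}
\mc{C}:=\{(u|_\Gamma,\pl_nu|_\Gamma)\,;\ u\in H^1(M),\ (\Delta_g+V)u=0,\ u|_{\pl M}\in C_0^\infty(\Gamma)\},
\end{equation}
where $\Delta_g$ is the positive Laplacian. This paper concerns dimension $2$. For higher dimensions see \cite{SU} and, for smooth metrics and one boundary patch, the recent preprint \cite{OA}.

Consider first \emph{full data}, $\Gamma=\pl M$. In the plane, Nachman \cite{Na} treated potentials coming from conductivities and Bukhgeim \cite{Bu} treated general regular potentials. Uniqueness in $L^p$ was obtained for $p>2$ by Bl{\aa}sten-Imanuvilov-Yamamoto \cite{BIY}, for $p>4/3$ by Bl{\aa}sten-Tzou-Wang \cite{BTW}, and very recently for all $p>1$ by Feizmohammadi \cite{Fe} and by C\^arstea-Wang \cite{CW}. On a known Riemann surface, Guillarmou-Tzou \cite{GT1} proved uniqueness for real $C^2$ potentials, and Ma \cite{Ma} reached $L^p$ with $p>4/3$.

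With \emph{partial data}, the known theorems require the potential to have a derivative. After the work of Imanuvilov-Uhlmann-Yamamoto \cite{IUY1}, uniqueness was shown for $C^{1,\alpha}$ potentials on a known surface by Guillarmou-Tzou \cite{GT2}, and for $W^{1,p}$ potentials, $p>2$, on planar domains by Imanuvilov-Yamamoto \cite{IY}. As for \emph{unknown geometry}, Lassas-Uhlmann \cite{LU} recover the surface when $V=0$ (see also \cite{Be}), smooth metrics and potentials on a planar domain are treated in \cite{IUY2}, and C\^arstea-Liimatainen-Tzou \cite{CLT} recover a surface and a smooth potential from full data.

We treat partial data and unknown geometry together, for a class of potentials larger than in any of these works. Call a complex Borel measure $V$ on the interior of $M$ \emph{admissible} if for each $\eps>0$ there is $C_\eps$ with
\begin{equation}\label{adm}
\int_M|u|^2\,d|V|\leq \eps\|du\|_{L^2}^2+C_\eps\|u\|_{L^2}^2,\qquad u\in C^\infty(M).
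\end{equation}
A function $V$ is identified with the measure $V{\rm dv}_g$. Condition \eqref{adm} is the classical hypothesis under which $\Delta_g+V$ is defined as a form sum. By Trudinger's inequality it holds for $V\in L\log L$, hence for $V\in L^p$, $p>1$. It also holds for Kato class measures, such as the arc length of a smooth curve. The Neumann datum in \eqref{cauchy} is understood weakly and as a density, that is, as the functional
\[w|_{\pl M}\mapsto \int_M du\wedge\star dw+\int_M uw\,dV,\qquad w\in C^\infty(M),\ w|_{\pl M}\in C_0^\infty(\Gamma).\]

\begin{theorem}\label{main}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be smooth compact connected orientable Riemannian surfaces with boundary, and let $V_1,V_2$ be admissible potentials on them. Let $\Gamma$ be a non-empty open subset of $\pl M_1$, identified by a diffeomorphism with an open subset of $\pl M_2$, and let $\mc{C}_1,\mc{C}_2$ be the Cauchy data spaces on $\Gamma$. If $\mc{C}_1=\mc{C}_2$, there is a conformal diffeomorphism $F:M_1\to M_2$ such that
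\[F|_\Gamma={\rm Id},\qquad F_*V_1=V_2\ \textrm{ as measures}.\]
\end{theorem}

For functions, the last identity reads $V_1=e^{2\tau}V_2\circ F$, where $F^*g_2=e^{2\tau}g_1$. Such a map $F$ preserves $\mc{C}$, so nothing more can be determined. No assumption is made on the Dirichlet spectrum. Taking $V_1=V_2=-k^2\neq0$ shows that partial data at one non-zero frequency determine a Riemannian surface up to isometry. A conformal automorphism fixing a boundary arc pointwise is the identity, so we also get:

\begin{coro}\label{known}
On a fixed surface $(M,g)$ as above, an admissible potential is determined by its Cauchy data on any non-empty open subset of $\pl M$.
\end{coro}

To our knowledge this is new for bounded potentials on a disc with partial data, and for $L\log L$ potentials on a disc with full data.

The proof uses no Morse phases, stationary phase or $\bar\pl$ equation in a spectral parameter. Equality of the data attaches to a solution $u$ for $V_1$ a solution $u+Ru$ for $V_2$. A Carleman estimate shows that $Ru(p)$ is small compared with $e^{-\varphi}u$, for large harmonic weights $\varphi$ vanishing at $p$. The main step, Proposition \ref{decomp}, writes a solution vanishing at $p$ as a sum of solutions, each controlled by its own large weight, with bounded total norm. This forces $Ru(p)=0$.

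Several ingredients are borrowed. The factorization of the Green operator through two Cauchy transforms is due to Bukhgeim \cite{Bu}, see \cite{GT3} on surfaces. Phases that are real on the inaccessible boundary come from \cite{IUY1,GT2}, and reflection across it from \cite{Is,Tz}. Exponential solutions are used to detect the complex structure in \cite{CLT}, and a surface is recovered from its holomorphic functions in \cite{Be}. The proof of Proposition \ref{decomp} is modelled on the solution of the Cousin problem.

We give two applications to scattering. If $g=\bar g/x^2$ is an asymptotically hyperbolic metric on the interior of $M$, with $x$ a boundary defining function, we define the scattering data at zero energy on $\Gamma$ by \eqref{cauchy}, where $H^1$ and $\pl_n$ refer to $\bar g$.

\begin{coro}\label{AH}
Let $M_1,M_2,\Gamma$ be as in Theorem \ref{main}. Let $g_j$ be asymptotically hyperbolic metrics, and $V_j$ measurable functions with $|V_j|\leq Cx^{1+\delta}$ for some $\delta>0$. If the scattering data at zero energy agree on $\Gamma$, the conclusion of Theorem \ref{main} holds. If both metrics have curvature $-1$, then $F$ is an isometry and $V_1=V_2\circ F$.
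\end{coro}

\begin{coro}\label{obstacle}
For $j=1,2$, let $K_j\subset\rr^2$ be a smooth compact obstacle with connected complement, and let $V_j\in L^p(\rr^2\setminus K_j)$, $p>1$, be real with bounded support. If the scattering amplitudes of $\Delta+V_j$, with Dirichlet condition on $\pl K_j$, agree at one energy $k^2>0$, then $K_1=K_2$ and $V_1=V_2$.
\end{coro}

\section{Holomorphic Weights on the Doubled Surface}

\subsection{Solutions and Cauchy data}
From now on $\Delta u$ denotes the distribution $w\mapsto\int du\wedge\star dw$, which depends only on the complex structure, and $Pu:=\Delta u+uV$. Pairings are bilinear. A \emph{solution} is an $H^1$ function with $Pu=0$ in the interior.

By Rellich's theorem, \eqref{adm} says that the restriction of continuous $H^1$ functions extends to a compact operator $J:H^1\to L^2(|V|)$. We take this as the definition of admissibility on other domains, and usually omit $J$. An admissible measure has no atoms, and $J$ commutes with multiplication by smooth functions.

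Let $H_\Gamma$ be the closure of $C_0^\infty(\Gamma)$ in $H^{1/2}(\pl M)$, and let $\mc{N}$ be the space of solutions on $M$ with trace in $H_\Gamma$.

\begin{lemma}\label{closure}
The trace map $\mc{N}\to H_\Gamma$ is Fredholm. The Cauchy data of the elements of $\mc{N}$ form the closure of $\mc{C}$ in $H_\Gamma\x H_\Gamma'$.
\end{lemma}
\begin{proof}
The operator $P:H_0^1\to H^{-1}$ is a compact perturbation of an isomorphism, which gives the first claim. A dense subspace meets a closed subspace of finite codimension in a dense subset of the latter. Hence solutions with trace in $C_0^\infty(\Gamma)$ are dense in $\mc{N}$. Finally, the Cauchy data map on $\mc{N}$ has closed range because its first component is Fredholm.
\end{proof}

\subsection{Gluing and doubling}
Assume the hypotheses of Theorem \ref{main}. Choose an arc $\Gamma'\Subset\Gamma$ with coordinate $s\in(-3,3)$, and collar coordinates $(s,t)$, $t\geq0$, on each $M_j$ near $\Gamma'$. Orient $M_j$ by $ds\wedge dt$. Let $\beta\geq 0$ be a smooth function which is positive exactly on $I:=(-2,2)$, and set
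\[E:=\{(s,t);\ s\in I,\ -\beta(s)<t<0\},\qquad X_j:=M_j\cup\bar E .\]
Then $X_j$ is a smooth compact surface with boundary. We give it the metric $g_j$ on $M_j$ and $ds^2+dt^2$ on $E$. Let $S_j$ be the double of $X_j$ and $\sigma$ its involution, whose fixed set is $\pl X_j$.

The doubled metric is measurable and uniformly comparable to a smooth one. By the measurable Riemann mapping theorem \cite{AIM}, it makes $S_j$ a closed Riemann surface, with holomorphic charts that are quasiconformal for the original smooth structure. This change of charts preserves continuity, null sets, $H^1$ and the Dirichlet integral, and therefore admissibility. The map $\sigma$ is antiholomorphic and $s+it$ is holomorphic on $E$. We extend $V_j$ by zero to $X_j$ and then evenly to $S_j$, and put $P_j:=\Delta+V_j$.

Let $z$ be an affine function of $s+it$ such that $\{|z|\leq1\}\subset E$. Write $D_r:=\{|z|<r\}$, let $b$ be the point $z=0$, and define
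\[Y_j:=S_j\setminus(\bar D_{1/4}\cup\sigma\bar D_{1/4}),\qquad U:=(E\cup\sigma E)\cap Y_j.\]
The set $U$ is common to $Y_1$ and $Y_2$, and its complement in $Y_j$ is compact. A function is \emph{odd} if $u\circ\sigma=-u$.

\begin{lemma}\label{match}
For each odd solution $u_1$ of $P_1$ on $Y_1$ there is an odd solution $u_2$ of $P_2$ on $Y_2$ with $u_2=u_1$ in $U$. The same holds with the indices exchanged.
\end{lemma}
\begin{proof}
The Cauchy data spaces on $\Gamma'$ agree, and $H_{\Gamma'}$ is the same for both surfaces. Being odd, $u_1$ vanishes on $\pl X_1$. Its trace on $\pl M_1$ is thus supported in $\bar I$ and belongs to $H_{\Gamma'}$. By Lemma \ref{closure}, some solution $u_2$ on $M_2$ has the same Cauchy data on $\Gamma'$ and vanishes on the rest of $\pl M_2$.

Extend $u_2$ by $u_1$ on $E\setminus\bar D_{1/4}$. Equality of the Dirichlet data gives an $H^1$ function vanishing on $\pl X_2$, and equality of the Neumann data gives the weak equation across $I$. The odd extension is a solution on $Y_2$. Indeed, the even part of a test function contributes nothing by symmetry, and its odd part restricts to an element of $H_0^1(X_2\cap Y_2)$.
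\end{proof}

\subsection{Symmetric holomorphic functions}
We drop the index $j$. The Riemann-Roch theorem \cite{Fo} has the following consequences.
\begin{itemize}
\item[(R1)] A meromorphic function on $S$ with no pole except $b$ can be given arbitrary finite jets at finitely many other points. In particular, every meromorphic function is a quotient of two such functions.
\item[(R2)] The principal parts at $b$ of such functions have finite codimension among all principal parts.
\end{itemize}
Put $f^\#:=\overline{f\circ\sigma}$. Let $\mc{A}$ be the real algebra of meromorphic functions $\Phi=\Phi^\#$ with no poles except $b$ and $\sigma b$. For $f$ as in (R1) we have $f+f^\#\in\mc{A}$ and $f\in\mc{A}+i\mc{A}$. We always write $\Phi=\varphi+i\psi$, with matching indices. For $\Phi\in\mc{A}$, the function $\varphi$ is even and $\psi$ is odd. Distances $d$ and balls refer to a fixed smooth $\sigma$-invariant conformal metric on $S$.

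\begin{lemma}\label{weights}
Let $p\in Y\setminus\pl X$ and $Z:=\{p,\sigma p\}$. There are finitely many $\Phi_\alpha\in\mc{A}$ and $c>0$ such that $\varphi_\alpha=0$ on $Z$ and $\max_\alpha\varphi_\alpha\geq c\,d(\cdot,Z)$ on $\bar Y$.
\end{lemma}
\begin{proof}
We use $\Phi=f+f^\#$ with $f$ as in (R1) and $f|_Z=0$. Then $\varphi=\re f+\re f\circ\sigma$ vanishes on $Z$. Taking $df(\sigma p)=0$, we can prescribe $d\varphi(p)$ freely. Two such functions and their negatives give the inequality near $p$, hence near $\sigma p$. For $x\in\bar Y\setminus Z$, the choice $f(x)=f(\sigma x)=1$ gives $\varphi(x)=2$. We conclude by compactness.
\end{proof}

\section{Carleman Estimate for Admissible Potentials}\label{secCarleman}

In this section $Y$ is any smooth relatively compact domain in a connected non-compact Riemann surface $\Sigma$, and $d$ is the distance of a smooth metric. The canonical bundle of $\Sigma$ is trivial \cite[\S30]{Fo}, so there is a holomorphic $1$-form $\omega$ without zeros. Set $dA:=\frac i2\omega\wedge\bar\omega$ and define scalar operators $\pl,\bar\pl$ by $df=(\pl f)\omega+(\bar\pl f)\bar\omega$. We identify a function $f$ with the density $f\,dA$, so that $\Delta=-4\pl\bar\pl$. Lebesgue spaces and the words ``almost every'' refer to $dA$ unless another measure is named.

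Let $V$ be admissible on $Y$. Fix a positive admissible measure $\lambda$ with $\lambda\geq|V|$ and $\lambda\geq dA$, and put
\[\|u\|_\varphi:=\|e^{-\varphi}u\|_{L^2(\lambda)},\qquad L(x,y):=1+\log^+\frac1{d(x,y)}.\]
Treating separately the cases $d(x,p)\geq2r$ and $d(x,p)<2r$, one finds
\begin{equation}\label{Lball}
\|L(x,\cdot)\|_{L^2(B(p,r)\cap Y)}\leq Cr\,L(x,p).
\end{equation}
We call $p\in Y$ \emph{good} if $L(p,\cdot)\in L^2(\lambda)$. Almost every point is good, by Fubini's theorem. The \emph{value} $u(p)$ of a function is the limit of its means over $B(p,r)$ as $r\to0$, when this limit exists.

A \emph{family of phases} is a compact subset $\mc{K}$ of a finite dimensional space of holomorphic functions on $\Sigma$, containing no constant function. Below, $\eps_n$ denotes a sequence tending to $0$, which may depend on $\mc{K}$ and on the good point under consideration.

\begin{proposition}\label{green}
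Let $\mc{K}$ be a family of phases. For $n$ large and $\Phi\in n\mc{K}$ there is a linear map $G_\Phi:H^1(Y)'\to H^1(Y)$ with the following properties, uniformly in $\Phi$.
\begin{itemize}
\item[(i)] $PG_\Phi f=f$ in $Y$, and $G_\Phi Pv=v$ if $v\in H^1(Y)$ has compact support.
\item[(ii)] If $q\in L^2(\lambda)$ and $p$ is good, then $v:=G_\Phi(q\lambda)$ has a value at $p$, and
\[\|v\|_\varphi+e^{-\varphi(p)}|v(p)|\leq\eps_n\|q\|_\varphi .\]
\item[(iii)] If $f\in L^{3/2}(Y)$, then
\[\|G_\Phi f\|_\varphi\leq C\Big\|\int_YL(\cdot,y)e^{-\varphi(y)}|f(y)|\,dA(y)\Big\|_{L^2(\lambda)}.\]
\end{itemize}
Moreover, every solution of $P$ on $Y$ has a value at every good point.
\end{proposition}

\begin{proof}
\emph{Cauchy transforms.} We use the Behnke-Stein kernel \cite{BS}. This is a function $\mathsf{c}(x,y)$, holomorphic off the diagonal of $\Sigma\x\Sigma$, such that $\mathsf{c}(x,y)-(\pi\int_y^x\omega)^{-1}$ is holomorphic near the diagonal. It exists because the first Cousin problem is solvable on the Stein manifold $\Sigma\x\Sigma$ \cite[\S5.5]{Ho}.

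Let $\sC$ and $\bar\sC$ be the integral operators on $(Y,dA)$ with kernels $\mathsf{c}$ and $\bar{\mathsf{c}}$. Locally they are the planar Cauchy transforms, up to smooth kernels. Hence $\bar\pl\sC={\rm Id}$ and $\pl\bar\sC={\rm Id}$, while $\sC\bar\pl v=\bar\sC\pl v=v$ for $v\in C_0^\infty(Y)$. These operators and their transposes are bounded from $L^2(Y)$ to $H^1(Y)$. By duality $\bar\sC$ extends to a bounded map $H^1(Y)'\to L^2(Y)$.

\emph{The case $V=0$.} For any holomorphic $\Phi$ define
\[G^0_\Phi:=-\tfrac14\,e^{\Phi}\,\sC\,e^{-2i\psi}\,\bar\sC\,e^{-\bar\Phi}:H^1(Y)'\to H^1(Y).\]
Since $\Phi-2i\psi=\bar\Phi$, the identities above give $\Delta G_\Phi^0f=f$, and $G^0_\Phi\Delta v=v$ for $v\in C_0^\infty(Y)$. By continuity (i) holds.

We claim that $e^{-2i\psi}\to0$ weak-$*$ in $L^\infty(Y)$ along any sequence $\Phi=n\Psi_n$ with $\Psi_n\in\mc{K}$ and $n\to\infty$. We may assume that $\Psi_n$ converges to a non-constant $\Psi$. If $f\in C_0^\infty(Y)$ is supported away from the finitely many critical points of $\Psi$ in $\bar Y$, an integration by parts gives $\int fe^{-2i\psi}dA=O(1/n)$. Such functions are dense in $L^1(Y)$, which proves the claim.

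In particular, multiplication by $e^{-2i\psi}$ tends to $0$ in the weak operator topology of $L^2(Y)$. The map $J:H^1(Y)\to L^2(\lambda)$ is compact, and so is its transpose $J^t:q\mapsto q\lambda$. Therefore
\[\big\|(J\sC)\,e^{-2i\psi}\,(\bar\sC J^t)\big\|_{L^2(\lambda)\to L^2(\lambda)}\to0,\]
which is the bound $\|G_\Phi^0(q\lambda)\|_\varphi\leq\eps_n\|q\|_\varphi$.

By Fubini's theorem, for almost every $x$,
\begin{equation}\label{kernel}
G_\Phi^0(q\lambda)(x)=-\tfrac14e^{\Phi(x)}\int_Yk_\Phi(x,y)e^{-\overline{\Phi(y)}}q(y)\,d\lambda(y),
\end{equation}
where
\[k_\Phi(x,y):=\int_Y\mathsf{c}(x,\zeta)\,\overline{\mathsf{c}(\zeta,y)}\,e^{-2i\psi(\zeta)}dA(\zeta).\]
This kernel is continuous off the diagonal. As $|\mathsf{c}|\leq C/d$, we have $|k_\Phi|\leq CL$ with $C$ independent of $\Phi$. By the claim, $k_\Phi(x,y)\to0$ for $x\neq y$.

Let $p$ be good. By \eqref{Lball}, the mean of $|k_\Phi(\cdot,y)|$ over $B(p,r)$ is at most $CL(p,y)$. Dominated convergence shows that $G_\Phi^0(q\lambda)$ has a value at $p$, given by \eqref{kernel}. It also shows that $\|k_\Phi(p,\cdot)\|_{L^2(\lambda)}\to0$. The Cauchy-Schwarz inequality completes the proof of (ii).

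For $f\in L^{3/2}$, the function $G_\Phi^0f$ is continuous and is given by \eqref{kernel} with $f\,dA$ in place of $q\lambda$. So (iii) follows from $|k_\Phi|\leq CL$.

\emph{The general case.} Write $V=m\lambda$ with $|m|\leq1$. For $n$ large, $T:q\mapsto JG_\Phi^0(mq\lambda)$ has norm at most $1/2$ for $\|\cdot\|_\varphi$. The equation
\[v=G_\Phi^0(f-vV)\]
then has a unique solution in $H^1(Y)$, determined by $Jv=(1+T)^{-1}JG^0_\Phi f$. We set $G_\Phi f:=v$. Clearly $Pv=f$, and the second part of (i) follows from uniqueness. The bound $\|v\|_\varphi\leq2\|G_\Phi^0f\|_\varphi$ gives (iii) and the norm estimate in (ii). For $f=q\lambda$ we have $v=G_\Phi^0((q-mv)\lambda)$ with $\|q-mv\|_\varphi\leq2\|q\|_\varphi$, which gives the estimate at $p$.

Finally, if $Pu=0$ then $u+G_0^0(uV)$ is harmonic, so $u$ has a value at each good point.
\end{proof}

Since $dA\leq\lambda$, parts (i) and (ii) contain the Carleman estimate
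\begin{equation}\label{carleman}
\|e^{-\varphi}v\|_{L^2}\leq\eps_n\|e^{-\varphi}Pv\|_{L^2},\qquad\Phi\in n\mc{K},
\end{equation}
for compactly supported $v\in H^1(Y)$ with $Pv\in L^2$. It implies unique continuation in the usual way.

\begin{coro}\label{ucp}
On a connected Riemann surface with a locally admissible potential, an $H^1_{\rm loc}$ solution that vanishes on a non-empty open set vanishes identically.
\end{coro}
\begin{proof}
Otherwise there is a coordinate $\zeta$ in which $u=0$ on $\{|\zeta|<1\}$ and $1\in\supp u$. Let $Y$ be a small disc centred at $1$, and let $\chi\in C_0^\infty(Y)$ equal $1$ near $1$. On $\supp u$ we have $\re(1/\zeta)\leq1$, with equality only at $\zeta=1$. Thus $\re(1/\zeta)\leq1-\delta$ on the support of $P(\chi u)=[\Delta,\chi]u\in L^2$, for some $\delta>0$. Apply \eqref{carleman} with $\Phi=-n/\zeta$ and let $n\to\infty$. This gives $u=0$ near $1$, a contradiction.
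\end{proof}

\section{Complex Geometric Optics and Decomposition of Solutions}\label{secCGO}

We return to one of the doubled surfaces, with $\Sigma=S\setminus\{b,\sigma b\}$, and take $\lambda$ invariant under $\sigma$. Then $\sigma$ preserves the set of good points, and it preserves $\|\cdot\|_\varphi$ for $\Phi\in\mc{A}$.

\subsection{Odd exponential solutions}

\begin{lemma}\label{cgo}
Let $\Phi\in\mc{A}$ be non-constant. For $n$ large there is an odd solution $w_n=e^{n\varphi}(a_n+r_n)$ on $Y$, where $a_n$ is smooth and
\[2|\psi|\leq|a_n|\leq C,\qquad\|r_n\|_{L^2(\lambda)}\to0,\qquad r_n(p)\to0\ \textrm{ at each good point }p.\]
\end{lemma}
\begin{proof}
The function $u:=e^{(n+i)\Phi}-G_{n\Phi}(e^{(n+i)\Phi}V)$ is a solution. Take $w_n:=u-u\circ\sigma$ and
\[a_n:=e^{i\varphi}\big(e^{in\psi-\psi}-e^{-in\psi+\psi}\big).\]
Then $|a_n|\geq2|\sinh\psi|\geq2|\psi|$, and the bounds on $r_n$ come from Proposition \ref{green}(ii).
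\end{proof}

\subsection{Decomposition of a solution vanishing at a point}

\begin{proposition}\label{decomp}
Let $p\in Y\setminus\pl X$ be good, and let $u$ be an odd solution on $Y$ such that
\begin{equation}\label{regular}
u(p)=0,\qquad\sup_{r>0}\ r^{-2}\int_{B(p,r)\cap Y}|du|^2\,dA<\infty.
\end{equation}
There are a family of phases $\mc{K}\subset\mc{A}$, with real parts vanishing at $p$, and a constant $C$, with the following property. For every large integer $n$ there are finitely many odd solutions $u_\nu$ on $Y$ and phases $\Phi_\nu\in n\mc{K}$ such that
\[u=\sum_\nu u_\nu,\qquad\sum_\nu\|u_\nu\|_{\varphi_\nu}\leq C .\]
\end{proposition}

\begin{proof}
Take $Z$ and $\Phi_\alpha$ from Lemma \ref{weights} and set $\rho:=(\sum_\alpha\varphi_\alpha^2)^{1/2}$. On $\bar Y$, the function $\rho$ is comparable to $d(\cdot,Z)$, and $\max_\alpha\varphi_\alpha\geq2c\rho$ for some $c>0$. For $r\in2^\zz$ put $A_r:=\{x\in Y;\ r\leq\rho(x)<2r\}$.

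By \eqref{regular} and the Poincar\'e inequality, the means of $u$ over $B(p,r)$ and $B(p,r/2)$ differ by $O(r)$. They tend to $u(p)=0$, so they are $O(r)$. Using the Poincar\'e inequality again, and oddness near $\sigma p$, we get
\begin{equation}\label{shell}
\|u\|_{L^2(A_r)}\leq Cr^2,\qquad\|du\|_{L^2(A_r)}\leq Cr .
\end{equation}

\emph{A partition of unity.} Let $\eta$ be a smooth non-decreasing function on $\rr$, zero on $(-\infty,c]$ and positive elsewhere. On $\bar Y\setminus Z$ define
\[\chi_\alpha:=\frac{\eta(\varphi_\alpha/\rho)}{\sum_\beta\eta(\varphi_\beta/\rho)}.\]
Then $\sum_\alpha\chi_\alpha=1$, $|\nabla^l\chi_\alpha|\leq C\rho^{-l}$ for $l\leq2$, and $\varphi_\alpha\geq c\rho$ on $\supp\chi_\alpha$. We discard any $\chi_\alpha$ that vanishes identically.

Call $\alpha,\beta$ \emph{adjacent} if the supports of $\chi_\alpha$ and $\chi_\beta$ meet in $\bar Y\setminus Z$; this includes $\alpha=\beta$. Let $\mc{K}$ be the union of the segments $[\Phi_\alpha,\Phi_\beta]$ over adjacent pairs. The real part of an element of such a segment is zero at $p$ and positive at a common point of the two supports. So $\mc{K}$ contains no constant, and is a family of phases.

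Define
\[f_{\alpha\beta}:=\chi_\beta[\Delta,\chi_\alpha]u-\chi_\alpha[\Delta,\chi_\beta]u=-f_{\beta\alpha}.\]
This function vanishes outside $\supp\chi_\alpha\cap\supp\chi_\beta$, and $|f_{\alpha\beta}|\leq C(\rho^{-2}|u|+\rho^{-1}|du|)$. By \eqref{shell},
\begin{equation}\label{fshell}
\|f_{\alpha\beta}\|_{L^2(A_r)}\leq C .
\end{equation}
Summing over $r$ shows that $f_{\alpha\beta}\in L^{3/2}(Y)$. Similarly, \eqref{shell} gives $\chi_\alpha u\in H^1(Y)$. Since $\sum_\beta\chi_\beta=1$ and $Pu=0$,
\begin{equation}\label{cocycle}
P(\chi_\alpha u)=\sum_\beta f_{\alpha\beta}
\end{equation}
in $Y\setminus Z$. This holds in all of $Y$, because both sides lie in $H^{-1}(Y)$ and $C_0^\infty(Y\setminus Z)$ is dense in $H_0^1(Y)$.

\emph{A gain of $1/n$.} Let $\alpha,\beta$ be adjacent and $\Phi\in n[\Phi_\alpha,\Phi_\beta]$. Then $\varphi\geq cn\rho$ wherever $f_{\alpha\beta}\neq0$. By \eqref{Lball}, \eqref{fshell} and the Cauchy-Schwarz inequality on each $A_r$,
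\[\int_YL(x,y)e^{-\varphi(y)}|f_{\alpha\beta}(y)|\,dA(y)\leq C\big(L(x,p)+L(x,\sigma p)\big)\sum_{r\in2^\zz}re^{-cnr}.\]
The last sum is $O(1/n)$, and $p,\sigma p$ are good. Proposition \ref{green}(iii) therefore gives
\begin{equation}\label{gain}
\|G_\Phi f_{\alpha\beta}\|_\varphi\leq C/n .
\end{equation}

\emph{The decomposition.} For adjacent $\alpha,\beta$ put $\Phi^l_{\alpha\beta}:=(n-l)\Phi_\alpha+l\Phi_\beta\in n\mc{K}$, $0\leq l\leq n$. Define
\[u_\alpha:=\chi_\alpha u-G_{n\Phi_\alpha}\sum_\beta f_{\alpha\beta},\qquad
u^l_{\alpha\beta}:=\tfrac12\big(G_{\Phi^l_{\alpha\beta}}-G_{\Phi^{l+1}_{\alpha\beta}}\big)f_{\alpha\beta}\quad(0\leq l<n).\]
All these functions are solutions on $Y$, by \eqref{cocycle} and Proposition \ref{green}(i). The antisymmetry of $f_{\alpha\beta}$ gives
\[u-\sum_\alpha u_\alpha=\sum_{\alpha,\beta}G_{n\Phi_\alpha}f_{\alpha\beta}
=\tfrac12\sum_{\alpha,\beta}(G_{n\Phi_\alpha}-G_{n\Phi_\beta})f_{\alpha\beta}
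=\sum_{\alpha,\beta}\sum_{l=0}^{n-1}u^l_{\alpha\beta}.\]

Since $\varphi_\alpha\geq0$ on $\supp\chi_\alpha$, \eqref{gain} yields $\|u_\alpha\|_{n\varphi_\alpha}\leq\|u\|_{L^2(\lambda)}+C/n$. The difference $\varphi^{l+1}_{\alpha\beta}-\varphi^l_{\alpha\beta}=\varphi_\beta-\varphi_\alpha$ is bounded independently of $n$ and $l$. So \eqref{gain} also yields $\|u^l_{\alpha\beta}\|_{\varphi^l_{\alpha\beta}}\leq C/n$. There are $O(1)$ terms of the first kind and $O(n)$ of the second, so the sum of the norms is bounded.

Finally we replace each term by its odd part. This leaves the sum $u$ unchanged and does not increase the norms.
\end{proof}

\section{Recovering the Surface}\label{secSurface}

\begin{lemma}\label{sameweight}
If $\Phi_1\in\mc{A}_1$ and $\Phi_2\in\mc{A}_2$ have the same principal part at $b$, then $\Phi_1-\Phi_2$ is constant in $D_1$.
\end{lemma}
\begin{proof}
If the principal part is zero, both functions are constant. Assume that it is not zero, and that the harmonic function $\theta:=\varphi_1-\varphi_2$ on $D_1$ is not constant. Adding a real constant to $\Phi_2$, we arrange that $\max_{\bar D_{1/2}}\theta=0$. By the maximum principle there are $\delta>0$ and a disc $O\subset D_1\setminus\bar D_{1/2}$ on which $\theta\geq\delta$. After shrinking $O$ and $\delta$, we also have $|\psi_1|\geq\delta$ on $O$.

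Let $w_n$ be the solution on $Y_1$ given by Lemma \ref{cgo} for $\Phi_1$. Let $w_n'$ be an odd solution on $Y_2$ equal to $w_n$ in $U$, given by Lemma \ref{match}. Choose an even function $\chi\in C_0^\infty(Y_2)$ equal to $1$ outside $D_{1/2}\cup\sigma D_{1/2}$.

The function $w_n$ is harmonic in $U$ and $e^{-n\varphi_1}w_n$ is bounded in $L^2$. Interior estimates on discs of radius $1/n$ give $\|e^{-n\varphi_1}dw_n\|_{L^2(\supp d\chi)}\leq Cn$. On $\supp d\chi$ we have $\varphi_1\leq\varphi_2$, and $P_2(\chi w_n')=[\Delta,\chi]w_n$. So \eqref{carleman} on $Y_2$, with phase $n\Phi_2$, gives
\[\|e^{-n\varphi_2}w_n\|_{L^2(O)}\leq\|e^{-n\varphi_2}\chi w_n'\|_{L^2(Y_2)}\leq Cn .\]
But by Lemma \ref{cgo}, the left side is at least $e^{n\delta}\|a_n+r_n\|_{L^2(O)}\geq ce^{n\delta}$ for $n$ large. This is a contradiction.
\end{proof}

\begin{proposition}\label{surface}
There is a biholomorphism $F:S_1\to S_2$ which commutes with $\sigma$ and is the identity on $\bar E$. It restricts to a conformal diffeomorphism $M_1\to M_2$ equal to the identity on $I$.
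\end{proposition}
\begin{proof}
Identify meromorphic functions with their germs at $b$. The function fields $\mc{M}_1,\mc{M}_2$ of $S_1,S_2$ then become subfields of one field.

Let $\mc{L}$ be the set of $\Phi_1\in\mc{A}_1$ whose principal part at $b$ is that of a meromorphic function $f$ on $S_2$ with no other pole. By (R2), $\mc{L}$ has finite codimension in $\mc{A}_1$. Lemma \ref{sameweight}, applied with $\Phi_2=f+f^\#$, shows that $\mc{L}\subset\mc{M}_2$.

Let $\Phi\in\mc{A}_1$. The space $\{\Psi\in\mc{L};\ \Phi\Psi\in\mc{L}\}$ has finite codimension in the infinite dimensional space $\mc{A}_1$, so it contains some $\Psi\neq0$. Hence $\Phi=(\Phi\Psi)/\Psi\in\mc{M}_2$. By (R1) we obtain $\mc{M}_1\subset\mc{M}_2$, and by symmetry $\mc{M}_1=\mc{M}_2$.

A $\cc$-isomorphism between the function fields of closed Riemann surfaces is induced by a biholomorphism. So there is $F:S_1\to S_2$ such that $f_2\circ F=f_1$ whenever $f_1,f_2$ have the same germ at $b$. Taking $f_1$ with $b$ as its only pole shows that $F(b)=b$. Taking $f_1$ with a simple zero at $b$ then shows that $F={\rm Id}$ near $b$. By analytic continuation and continuity, $F={\rm Id}$ on $\bar E$.

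The holomorphic map $\sigma F\sigma F^{-1}$ fixes every point of the arc $\{t=-\beta(s),\ s\in I\}$, so it is the identity. Thus $F$ maps $\pl X_1$ onto $\pl X_2$, then $X_1$ onto $X_2$, and finally $M_1$ onto $M_2$. The homeomorphism $F:M_1\to M_2$ is conformal in the interior. By Schwarz reflection in isothermal boundary charts of $g_1$ and $g_2$, it is a diffeomorphism up to the boundary.
\end{proof}

\section{Recovering the Potential}

We use $F$ to identify $S_1$ with $S_2$. We now have two even potentials on one surface $S$, and we take
\[\lambda:=|V_1|+|V_2|+dA+\sigma^*dA.\]
Let $u$ be an odd solution of $P_1$ on $Y$, and let $u'$ be a solution of $P_2$ given by Lemma \ref{match}. The difference $Ru:=u'-u$ has compact support in $Y$, and
\begin{equation}\label{eqR}
P_2Ru=(V_1-V_2)u .
\end{equation}
By Proposition \ref{green}(i) for $P_2$, we have $Ru=G_\Phi((V_1-V_2)u)$ for every large phase. In particular $Ru$ is uniquely determined by $u$ and is linear in $u$. By Proposition \ref{green}(ii), for any family of phases $\mc{K}$ and any good point $p$,
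\begin{equation}\label{boundR}
|Ru(p)|\leq\eps_n\,e^{\varphi(p)}\|u\|_\varphi,\qquad\Phi\in n\mc{K},
\end{equation}
where $\eps_n\to0$ does not depend on $u$.

\begin{proposition}\label{Rzero}
For every odd solution $u$ of $P_1$ on $Y$, we have $Ru=0$.
\end{proposition}
\begin{proof}
Suppose first that $v$ is an odd solution of $P_1$ satisfying \eqref{regular} at a good point $p\notin\pl X$. Decompose $v=\sum_\nu v_\nu$ by Proposition \ref{decomp} and apply \eqref{boundR} to each term. Since $\varphi_\nu(p)=0$,
\[|Rv(p)|\leq\eps_n\sum_\nu\|v_\nu\|_{\varphi_\nu}\leq C\eps_n .\]
Letting $n\to\infty$ gives $Rv(p)=0$.

Now fix a non-constant $\Phi\in\mc{A}$, and let $w_n$ be the solutions of $P_1$ from Lemma \ref{cgo}. Almost every $p\in Y$ is good, satisfies $\psi(p)\neq0$, and is a Lebesgue point of $|du|^2$ and of all the $|dw_n|^2$. Fix such a point. It is not on $\pl X$, since $\psi$ is odd.

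For $n$ large we have $|w_n(p)|\geq|\psi(p)|e^{n\varphi(p)}$. The solution $v:=u-u(p)w_n/w_n(p)$ satisfies \eqref{regular}, so $Rv(p)=0$. By \eqref{boundR},
\[|Ru(p)|=|u(p)|\,\frac{|Rw_n(p)|}{|w_n(p)|}\leq\frac{|u(p)|}{|\psi(p)|}\,\eps_n\|w_n\|_{n\varphi}\longrightarrow0 .\]
Hence $Ru=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu:=|V_1-V_2|$. By \eqref{eqR} and Proposition \ref{Rzero}, every odd solution of $P_1$ vanishes $\mu$-almost everywhere. Applying this to the solutions $w_n$ associated with any non-constant $\Phi\in\mc{A}$, we get
\[4\int\psi^2\,d\mu\leq\int|a_n|^2d\mu=\int|r_n|^2d\mu\longrightarrow0 .\]
So $\psi=0$ on $\supp\mu$. Given $x\in Y\setminus\pl X$, choose $f$ as in (R1) with $f(x)=i$ and $f(\sigma x)=0$. Then $\Phi=f+f^\#$ has $\psi(x)=1$, so $x\notin\supp\mu$. This proves that $F_*V_1=V_2$.

It remains to show that $F={\rm Id}$ on all of $\Gamma$, and not only on $I$. If not, there is an arc $O\subset\Gamma$ with $F(O)\cap O=\emptyset$. By Lemma \ref{closure}, some solution $u_1$ on $M_1$ has a non-zero trace in $C_0^\infty(O)$. Let $u_2$ be a solution on $M_2$ with the same Cauchy data on $\Gamma$, as in \eqref{cauchy}.

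Then $u_1-u_2\circ F$ is a solution of $P_1$ on $M_1$ with zero Cauchy data on $I$. Its extension by zero to $E$ is a solution in the interior of $X_1$, so it vanishes by Corollary \ref{ucp}. But the traces of $u_1$ and $u_2\circ F$ are non-zero and have disjoint supports. This contradiction ends the proof.
\end{proof}

\section{Inverse Scattering}

\begin{proof}[Proof of Corollary \ref{AH}]
We have $\Delta_{g_j}+V_j=x^2(\Delta_{\bar g_j}+x^{-2}V_j)$. The function $x^{-2}V_j=O(x^{\delta-1})$ belongs to $L^p(M_j,\bar g_j)$ for some $p>1$, and $x^{-2}V_j{\rm dv}_{\bar g_j}=V_j{\rm dv}_{g_j}$. So Theorem \ref{main} applies to the compactified surfaces. The last assertion holds because a conformal class contains at most one complete metric of curvature $-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{obstacle}]
Let $B$ be an open disc containing the obstacles and the supports of the potentials. Put $M_j:=\bar B\setminus{\rm int}\,K_j$ and $\Gamma:=\pl B$, with potentials $V_j-k^2$. By Rellich's lemma, Corollary \ref{ucp} and the Fredholm alternative, the outgoing problem is uniquely solvable. Let $e_j(\cdot,\theta)$ be the total wave with incident direction $\theta$. Equality of the amplitudes and Rellich's lemma give $e_1=e_2$ outside $B$.

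These waves span a dense subspace of the space $\mc{N}_j$ of Lemma \ref{closure}. To see this, let $\ell\in H^1(M_j)'$ annihilate them, and let $w$ be the outgoing solution with source $\ell$. By Green's formula, the far field of $w$ in the direction $-\theta$ is a multiple of $\ell(e_j(\cdot,\theta))=0$. So $w=0$ outside $B$, and $w|_{M_j}\in H_0^1(M_j)$. Then for $u\in\mc{N}_j$,
\[\ell(u)=\int_{M_j}\big(\nabla w\cdot\nabla u+(V_j-k^2)wu\big)\,dx=0,\]
which proves the density.

By Lemma \ref{closure}, the Cauchy data of $\mc{N}_1$ and $\mc{N}_2$ form closed sets. They have a common dense subset, so they coincide, and $\mc{C}_1=\mc{C}_2$. The map $F$ of Theorem \ref{main} fixes $\pl B$ pointwise. It is therefore holomorphic and equal to the identity, which gives $K_1=K_2$ and $V_1=V_2$.
\end{proof}

\end{document}
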